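\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\K}{\mathbb K}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\ICG}{\mathsf{ICG}}
\newcommand{\Ga}{\Gamma}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ham}{\mathfrak{ham}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\wHoLB}{\widehat{\mathcal H\mathit{olieb}}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{On the size of the deformation complexes of Lie bialgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homotopy derivations of the Lie bialgebra properads are computed by Kontsevich's graph complexes, whose cohomology grows superexponentially with the genus. We locate this cohomology: in even genus, all but an exponentially small fraction of it lies at linear distance from both ends of the complex. The same method bounds the number of Vassiliev invariants of order $n$ by $n!\,(C/\log n)^n$, where earlier bounds improve on $n!$ only by an exponential factor. We also treat the finite-dimensional counterpart of the graph complex. We show that the cohomology of the Lie algebra of formal Hamiltonian vector fields in $2n$ variables is infinite-dimensional for every $n$, which answers a question going back to Gelfand, Kalinin and Fuks, and we determine its order of growth.
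\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Lie bialgebras and the growth of graph cohomology}
Let $\wHoLB_{c,d}$ be the genus completed minimal resolution of the properad of Lie bialgebras with operations of degrees $1-c$ and $1-d$. Merkulov and Willwacher \cite{MW} identified its derivation complex with an oriented graph complex, up to the rescaling class. Together with \cite{Wi2}, their theorem gives in every genus $g\geq 2$ an isomorphism
$$
H\big(\Der(\wHoLB_{c,d})\big)\cong H(\GC_N),\qquad N=c+d,
$$
where $\GC_N$ is Kontsevich's graph complex \cite{Ko}. This paper is about how large this cohomology is, and in which degrees it lives.

Write $b_N(g,k)$ for the dimension of the part of $H(\GC_N)$ represented by graphs of genus $g$ with $g+1+k$ vertices. It depends only on the parity of $N$, and for $N=2$ the integer $k$ is the cohomological degree. One has $k\leq g-3$, with equality for trivalent graphs.

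At the lower end, $H^0(\GC_2)$ is the Grothendieck--Teichm\"uller Lie algebra \cite{Wi1}. It has recently been shown to be free \cite{Op,Wi3}, and it grows exponentially. The whole cohomology is much larger. Borinsky \cite{Bo} proved that, for either parity of $N$,
\begin{equation}\label{euler}
\Big|\sum_k(-1)^kb_N(g,k)\Big|^{1/g}\sim \frac{g}{2\pi e}\qquad (g\to\infty,\ g\text{ even}).
\end{equation}
An Euler characteristic does not tell in which degrees these classes occur.

The upper end consists of trivalent graphs modulo the IHX relation. It is a close relative of the space $\cA_n$ of chord diagrams modulo the four-term relation, whose dimension bounds the number of independent Vassiliev knot invariants of order exactly $n$ \cite{BN}. Upper bounds for this number were found by Chmutov and Duzhin \cite{CD}, Ng \cite{Ng}, Stoimenow \cite{St}, Bollob\'as and Riordan \cite{BR}, and Zagier \cite{Za}. The last one is the best we know of, and equals $n!\,(6/\pi^2)^n$ up to a power of $n$. This is exponentially larger than the quantity $n!/(2\pi)^n$ in \eqref{euler}. So the known bounds left open that most graph cohomology is trivalent.

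Graph homology first arose in \cite{Ko} from the large $n$ limit of the continuous cohomology of the Lie algebra $\ham_{2n}$ of formal Hamiltonian vector fields in $2n$ variables. For fixed $n$, the question whether this cohomology is finite-dimensional goes back to Gelfand, Kalinin and Fuks \cite{GKF}; see also \cite{Fu,KM}. Perchik \cite{Pe} gave a generating function for its Euler characteristics and used it to detect finitely many classes for $n=1$. To our knowledge the question has remained open.

\subsection{Main Theorems}
We prove the following three theorems in \S4.

\subsubsection{\bf Theorem}\label{thmA}
{\em There are absolute constants $C,\ve>0$ with the following properties for all $N$.

{\rm (i)} For $g\geq3$ and $k\leq g-3$,
$$
b_N(g,k)\leq C^g\Big(g-k+\frac{g\log\log g}{\log g}\Big)^{g}.
$$

{\rm (ii)} For all large even $g$, the degrees $k$ outside the interval $[\ve g,(1-\ve)g]$ carry at most a fraction $2^{-g}$ of the genus $g$ cohomology of $\GC_N$, and hence of $\Der(\wHoLB_{c,d})$. Some $k$ inside this interval has $b_N(g,k)\geq (g/18)^g$.}

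\subsubsection{\bf Theorem}\label{thmB}
{\em Let $B_m$ be the number of partitions of a set with $m$ elements. For $n\geq 1$, both $\dim\cA_n$ and the dimension $b_N(n+1,n-2)$ of the trivalent graph cohomology are at most $16^nB_{n+1}$. In particular, for $n\geq 2$ the space of Vassiliev invariants of order at most $n$ has dimension at most}
$$
n!\,\Big(\frac{C}{\log n}\Big)^n .
$$

\medskip
The cohomology of $\ham_{2n}$ is graded by weight, a Hamiltonian of polynomial degree $k$ having weight $k-2$.

\subsubsection{\bf Theorem}\label{thmC}
{\em For every $n\geq1$ the continuous cohomology $H(\ham_{2n})$ is infinite-dimensional, and it is non-zero in infinitely many degrees. More precisely, there are $a_n,A_n>0$ such that for all large $W$,}
$$
\exp\big(a_nW^{\frac{2n}{2n+1}}\big)\leq \sum_{w\leq W}\dim H(\ham_{2n})_w\leq \exp\big(A_nW^{\frac{2n}{2n+1}}\big).
$$

\subsection{Some applications}
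By Chan, Galatius and Payne \cite{CGP}, $b_2(g,k)$ is the dimension of the top weight part of $H^{4g-6-k}(\mathcal M_g;\mathbb Q)$. Thus for large even $g$, almost all top weight cohomology of the moduli space of curves lies in degrees between $(3+\ve)g-6$ and $(4-\ve)g-6$.

We also show in \S\ref{appl} that $H(\GC_N)$ is not generated by the classes near its two ends, even if higher brackets are allowed. In particular, the trivalent classes and the Grothendieck--Teichm\"uller Lie algebra generate a vanishing fraction of it.

\subsection{Some notation}
The ground field $\K$ has characteristic zero, and $[n]=\{1,\dots,n\}$. The letter $C$ denotes a constant which may change from line to line. It is absolute, except in \S\ref{proofC}, where it may depend on $n$. A \emph{cycle} in a graph is an embedded circle, and \emph{disjoint} always means vertex-disjoint.

\subsection{Remark}
The first two theorems rest on one idea. We mark disjoint cycles until only a forest is left. Modulo simpler graphs, the order of the legs along a marked cycle does not matter. So if there are few marked cycles, little information remains, while graphs with many disjoint cycles are rare.

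Reordering legs along one circle is the Poincar\'e--Birkhoff--Witt argument of \cite{BN}. Posets of core subgraphs are a standard tool in the study of Outer space, see e.g.\ \cite{BF}. The bound at the lower end (Proposition \ref{low}) is a direct consequence of known results. The proof of Theorem \ref{thmC} is independent of the other two. It applies to Perchik's formula a saddle point method of the kind used by Wright \cite{Wr} for plane partitions.

We do not compute any of these cohomology groups, and we have not optimized $\ve$. The gap between Theorem \ref{thmB} and the known lower bounds of the form $e^{c\sqrt n}$ \cite{Da} remains very large.

\section{\bf Graph complexes and cyclic subgraphs}

\subsection{Graph complexes with coefficients}
Unless stated otherwise, a \emph{graph} is finite and connected, and all its vertices are at least trivalent. Multiple edges and tadpoles are allowed; tadpoles do not affect the cohomology of $\GC_N$ \cite{Wi1}. We fix the genus $g=\dim H_1(\Ga)\geq2$. A graph then has at most $2g-2$ vertices and $3g-3$ edges. Put
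$$
or(\Ga)=\det \K^{E(\Ga)}\otimes(\det H_1(\Ga))^{\otimes N}.
$$
A \emph{splitting} of a vertex divides its half-edges into two sets of size at least two, and joins the two resulting vertices by a new edge.

A \emph{coefficient system} $\cF$ assigns to each graph a finite-dimensional chain complex in non-negative degrees, contravariantly with respect to isomorphisms and contractions of forests. It defines a complex
$$
\GC(\cF)=\bigoplus_{[\Ga]}\big(or(\Ga)\otimes\cF(\Ga)\big)_{\mathrm{Aut}\,\Ga}.
$$
Its differential is the sum over all splittings, with the new edge placed first in $or$, plus the differential of $\cF$. An element of $or(\Ga)\otimes\cF_i(\Ga)$ has \emph{codegree}
$$
j=2g-2-\#V(\Ga)+i .
$$
The differential lowers $j$ by one, and we write $H_j(\cF)$ for the homology. The constant system $\K$ gives the genus $g$ part of $\GC_N$, and
$$
b_N(g,k)=\dim H_{g-3-k}(\K).
$$
The functor $\cF\mapsto\GC(\cF)$ is exact. It preserves quasi-isomorphisms, as one sees by filtering by the number of vertices.

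\subsection{Counting graphs}
We shall use that there are at most $C^m$ planar trees with at most $m$ edges, and the following lemma.

\subsubsection{\bf Lemma}\label{count}
{\em {\rm (i)} Let $A,B\geq1$, and suppose there are at most $A^wB$ kinds of objects of each weight $w\geq1$. Then there are at most $(2A)^me^{2B}$ multisets of objects of total weight $m$.

{\rm (ii)} At most $C^gg^{g-p}$ graphs of genus $g$ contain $p$ disjoint cycles. In particular, at most $(Cw)^w$ graphs have Euler characteristic $-w$.}

\begin{proof}
(i) At $z=1/(2A)$ the generating function of multisets is at most
$$
\prod_w(1-z^w)^{-A^wB}\leq\exp\Big(2B\sum_w2^{-w}\Big)=e^{2B}.
$$

(ii) Omit one edge from each of the $p$ cycles, and extend the remaining paths to a spanning tree. Cut the $g$ edges outside this tree in the middle. We obtain a tree with $2g$ leaves and at most $4g$ edges, in which the cycles have become disjoint paths from leaf to leaf. There are at most $C^g$ choices for the tree and the set of edges on these paths. The graph is recovered by closing up the paths and pairing the other $2(g-p)$ leaves, which can be done in at most $(2g)^{g-p}$ ways. The last claim is the case $p=1$, $g=w+1$.
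\end{proof}

\subsection{Cyclic subgraphs}
Call a subgraph $K\subset\Ga$ \emph{cyclic} if it is a non-empty union of cycles. It need not be connected. Its \emph{rank} is $r(K)=\dim H_1(K)$. For a subgraph $R\subset \Ga$, let $\Pi(R)$ be the poset of cyclic subgraphs of $R$.

For $K$ cyclic, taking complements identifies $\Pi(K)\cup\{\emptyset\}$ with the opposite of the lattice of flats of the cographic matroid of $K$. This is a geometric lattice of rank $r(K)$. By Folkman's theorem \cite{Fo,Bj}, the order complex of $\Pi(K)\setminus\{K\}$ has reduced homology only in its top degree $r(K)-2$. Denote this homology by $\St(K)$; for a cycle it is $\K$. Its dimension is the absolute value of the M\"obius function, which is a signed count of sets of edges. Hence
\begin{equation}\label{stbound}
\dim\St(K)\leq2^{\#E(K)}.
\end{equation}

Regard elements of $\St(K)$ as linear combinations of complete flags ending in $K$. Then
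$$
\cW(R)=\bigoplus_{K\in\Pi(R)}\St(K),\qquad \St(K)\text{ in degree }r(K)-1,
$$
is a subcomplex of the simplicial chains of $\Pi(R)$. Filtering by the rank of the largest member of a flag shows that the inclusion is a quasi-isomorphism. If $R$ contains a cycle, then $\Pi(R)$ has a greatest element. Therefore
\begin{equation}\label{whitney}
\text{the augmentation }\cW(R)\to\K\text{ is a quasi-isomorphism whenever $R$ contains a cycle.}
\end{equation}

Let $c:\Ga'\to\Ga$ contract a forest. Define $c^*K$ as the union of the cycles in $c^{-1}(K)$. It is the support of the subspace $H_1(K)\subset H_1(\Ga)=H_1(\Ga')$, and it has the same rank as $K$, because $c^{-1}(K)\to K$ is a homotopy equivalence. The assignment $K\mapsto c^*K$ is functorial and preserves inclusions and disjointness. Thus $\Ga\mapsto\cW(\Ga)$ is a coefficient system.

\section{\bf A resolution of the graph complex by disjoint subgraphs}

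\subsection{A tower of coefficient systems}
For $p\geq0$ define a subsystem of $\cW^{\otimes p}$ by
$$
\cT_p(\Ga)=\bigoplus_{K_1,\dots,K_p}\St(K_1)\otimes\dots\otimes\St(K_p),
$$
where the sum runs over sequences of pairwise disjoint cyclic subgraphs. In particular $\cT_0=\K$. The \emph{remainder} of such a sequence is the subgraph obtained from $\Ga$ by deleting the vertices of $K=K_1\cup\dots\cup K_p$ and all edges incident to them.

Let $\cS_p\subset\cT_p$ be the sum of the terms whose remainder contains a cycle. It is a subsystem: the differential of $\cW$ can only enlarge the remainder, and a cycle disjoint from $K$ lifts to a cycle disjoint from $c^*K$. Put $\cQ_p=\cT_p/\cS_p$, and note that $\cQ_0=0$.

\subsubsection{\bf Proposition}\label{tower}
{\em For every $p_0\geq1$,}
$$
\dim H_j(\K)\leq C^gg^{g-p_0}+\sum_{1\leq p<p_0}\dim H_j(\cQ_p).
$$

\begin{proof}
The augmentation of the last factor gives a map $\cT_{p+1}\to\cS_p$. Filter both sides by $r(K_1)+\dots+r(K_p)$. The associated graded map is a sum of maps \eqref{whitney}, with $R$ the remainder, tensored with identities. So the map is a quasi-isomorphism, and we obtain exact sequences
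$$
H_j(\cT_{p+1})\longrightarrow H_j(\cT_p)\longrightarrow H_j(\cQ_p).
$$
Let $I_p$ be the image of $H_j(\cT_p)$ in $H_j(\cT_0)$. Then $I_0=H_j(\K)$ and $\dim I_p-\dim I_{p+1}\leq\dim H_j(\cQ_p)$. Every class in $I_{p_0}$ is represented by a combination of graphs containing $p_0$ disjoint cycles. Now apply Lemma \ref{count}(ii).
\end{proof}

\subsection{Skeleta}\label{skel}
Consider a term of $\cQ_p(\Ga)$, so that the remainder is a forest. For a vertex $v$ of $K$, let $x(v)+2$ be its valence in $K$. Call $v$ \emph{essential} if $x(v)>0$. Removing the essential vertices cuts the space $K$ into open arcs and circles, which we call \emph{strands}. A \emph{site} is a strand or an essential vertex. A \emph{leg} is a half-edge which is attached to $K$ but does not belong to it.

If we detach all legs from $K$, the edges outside $K$ form a union of trees without bivalent vertices, whose leaves are the legs. An edge with both ends on $K$ counts as a tree with two leaves. The \emph{skeleton} of the term consists of:
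\begin{itemize}
\item the space $K$, with each component labelled by the index $i$ of the $K_i$ containing it;
\item the trees;
\item the map which sends each leaf to its site.
\end{itemize}
In other words, the skeleton forgets where on a strand the legs are attached.

\subsubsection{\bf Proposition}\label{quot}
{\em For $1\leq p\leq g$ and $0\leq j\leq 2g$ one has $\dim H_j(\cQ_p)\leq C^g(p+j)^g$.}

\begin{proof}
\emph{Step 1: a filtration.} Attach to each term the following five integers, and order the resulting tuples lexicographically:
$$
r(K),\qquad \sum_{v\in K}x(v)^2,\qquad \#\{\text{legs}\},\qquad \#\{\text{legs at essential vertices}\},\qquad -\#\{\text{vertices outside }K\}.
$$
The differential of $\cQ_p$ lowers the first entry. A splitting preserves the first entry. If it splits a vertex outside $K$, it lowers only the last entry. If it splits a vertex $v$ of $K$ into $v'$ and $v''$, there are the following cases.
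\begin{enumerate}
\item All half-edges of $K$ at $v$ go to $v'$. Then at least two legs are replaced by one. The second entry is unchanged and the third drops.
\item Both $v'$ and $v''$ receive half-edges of $K$, and the new edge is not in $c^*K$. Then $x(v)=x(v')+x(v'')+2$, and the second entry drops.
\item The new edge is in $c^*K$, so that $x(v)=x(v')+x(v'')$. If both summands are positive, the second entry drops. If exactly one is positive, the other vertex takes at least one leg. Then the second and third entries are unchanged and the fourth drops. If $x(v)=0$, all five entries are unchanged.
\end{enumerate}
So the tuples define a finite filtration. Its associated graded differential $\delta_0$ consists of the splittings of a vertex on a strand into two vertices on that strand. These preserve the skeleton. They only subdivide $K$, so they induce isomorphisms on the spaces $\St(K_i)$.

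\emph{Step 2: the complex of one skeleton.} Fix a skeleton, label its legs and orient its strands. On an arc with $m$ legs, the possible attachments are the ordered partitions of the legs into non-empty blocks. They index the cells into which the hyperplanes $y_a=y_b$ cut the open cube $(0,1)^m$. On a circle with $m$ legs they are the cyclically ordered partitions, which index the analogous cells of the torus $(S^1)^m/S^1$.

The lengths of the edges along the strands are coordinates on these cells, and $\delta_0$ is the cellular coboundary. Thus the labelled complex computes the compactly supported cohomology of a product of an open cube and a torus. The coefficients are the constant space $\bigotimes\St(K_i)$ tensored with the rank one local system $(\det H_1(\Ga))^{\otimes N}$. The torus has dimension at most $6g$. By \eqref{stbound}, the cohomology has dimension at most $2^{6g}2^{3g}$. Forgetting the labels amounts to taking coinvariants under a finite group, which cannot increase this dimension.

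\emph{Step 3: the number of skeleta.} A term of codegree $j$ satisfies $\sum_i(r(K_i)-1)\leq j$, because $\#V(\Ga)\leq2g-2$. Put $M=p+j\leq3g$, so that $r(K)\leq M$. Then $K$ has at most $M$ components, and $x:=-\chi(K)\leq M$. There are at most $2x$ essential vertices and $3x$ arcs, hence at most $6M$ sites.

The labelled circles form a multiset of at most $M$ elements of $[p]$, which gives at most $4^M$ choices. Give each of the other components of $K$ the weight $w=-\chi$, so that $1\leq w\leq M$. By Lemma \ref{count}(ii) there are at most $(Cw)^wp\leq(CM)^wM$ kinds of labelled components of weight $w$. By Lemma \ref{count}(i) there are at most $C^gM^x$ choices for the labelled space $K$ with a given $x$.

Give a tree with $w+1$ leaves the weight $w$. Once $K$ is fixed, there are at most $C^w(6M)^{w+1}$ kinds of trees of weight $w$ with leaves mapped to sites. Comparing Euler characteristics shows that the total weight of the trees is $g-1-x$. So Lemma \ref{count}(i) gives at most $C^gM^{g-1-x}$ choices for them.

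Multiplying and summing over $x$, we find that at most $C^gM^g$ skeleta occur in codegree $j$. Together with Steps 1 and 2 this proves the claim.
\end{proof}

\section{\bf Estimates of the cohomology}

\subsection{The proof of Theorem \ref{thmB}}
By \cite{BN}, $\cA_n$ is spanned by connected trivalent graphs with $2n$ vertices and a distinguished oriented cycle, the Wilson loop, modulo the antisymmetry, IHX and STU relations. The top cohomology of $\GC_N$ in genus $n+1$ is spanned by connected trivalent graphs with $2n$ vertices, modulo IHX. We treat both cases at once.

A \emph{marking} of such a graph is a maximal family of disjoint cycles, which contains the Wilson loop if there is one. Its \emph{type} is $(p,\lambda)$, where $p$ is the number of cycles and $\lambda$ is their total length. We say that a type is \emph{lower} than another if it has larger $p$, or the same $p$ and smaller $\lambda$. There are finitely many types, and every graph has a marking.

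By maximality, the edges outside the marked cycles form trees, as in \S\ref{skel}. The skeleton now consists of these trees and the partition of their leaves according to the cycle which carries them. We remember which cycle is the Wilson loop, but the other cycles are not labelled.

Take two adjacent legs on a marked cycle of length at least three. The IHX or STU relation at the edge between them has three terms: the given graph, the graph with the two legs interchanged, and the graph in which they are merged into one leg. In the third graph the $p$ marked cycles survive, with total length $\lambda-1$. Either they form a marking, or they extend to a marking with more cycles. In both cases the type is lower.

Adjacent transpositions generate all reorderings of the legs on a cycle. So modulo graphs with a marking of lower type, a marked graph is determined up to sign by its skeleton. By induction on the type, the dimension in question is at most the number of skeleta.

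We encode a skeleton as follows. Give the number $1$ to the Wilson loop, or to any marked cycle if there is no Wilson loop. For $i=1,2,\dots$, list the trees which have a leaf on cycle $i$ and have not been listed before. Root each of them at such a leaf and draw it in the plane. Read its other leaves from left to right, and give the next unused number to each cycle met for the first time. As the graph is connected, all trees and cycles are reached.

A tree with $m$ leaves accounts for $2m-2$ vertices of the graph. Hence there are exactly $n$ leaves other than roots, and so at most $n$ trees and $n+1$ cycles. The skeleton is determined by the following data.
\begin{enumerate}
\item A sequence of planar rooted binary trees with $n$ non-root leaves in total. These are counted by a Catalan number, which is at most $4^n$.
\item The numbers of the cycles at the roots. They form a weakly increasing sequence in $[n+1]$ of given length at most $n$, which leaves at most $4^n$ choices.
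\item The numbers of the cycles at the other $n$ leaves. Preceded by $1$, they form a sequence in which new values appear in the order $1,2,3,\dots$. Such sequences correspond to the $B_{n+1}$ partitions of $[n+1]$.
\end{enumerate}
This gives the bound $16^nB_{n+1}$. The last assertion follows from the standard estimate $B_{n+1}\leq(Cn/\log n)^n$ and the fact that Vassiliev invariants of order at most $n$, modulo those of lower order, embed into $\cA_n^*$. \hfill$\square$

\subsection{The proof of Theorem \ref{thmA}}
For (i), put $j=g-3-k$. We may assume $j\leq2g$, since otherwise there are no graphs. Take
$$
p_0=\Big\lceil \frac{g\log\log g}{\log g}\Big\rceil,\qquad\text{so that}\qquad g^{g-p_0}\leq\Big(\frac g{\log g}\Big)^g .
$$
Propositions \ref{tower} and \ref{quot} give
$$
b_N(g,k)\leq C^g(g/\log g)^g+p_0\,C^g(p_0+j)^g,
$$
which implies (i).

For (ii) we also need a bound at the lower end. It comes from the cosimplicial description of graph cohomology in \cite{Wi1,FTW} (see also \cite[\S3]{NW}) and the hair map of \cite{TW}. We include the derivation.

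\subsubsection{\bf Proposition}\label{low}
{\em One has $b_N(g,k)\leq(k+3)^{g+1}$ for $k\geq-2$, and $b_N(g,k)=0$ for $k<-2$.}

\begin{proof}
We use graphs without tadpoles. Let $\ICG_N(n)$ be the complex of internally connected graphs. These have $n$ labelled external vertices and at least trivalent internal vertices, and are connected after removal of the external vertices. The \emph{weight} of such a graph is its number of edges minus its number of internal vertices.

We quote the following theorem (\cite{SW} for $N=2$, and \cite{FTW} in general). In weight $g$, the cohomology of $\ICG_N(n)$ is concentrated on graphs with $g-1$ internal vertices, and it is the weight $g$ part of the graded Drinfeld--Kohno Lie algebra. That Lie algebra is an iterated extension of free graded Lie algebras on $1,\dots,n-1$ generators. So this cohomology has dimension at most $n^{g+1}$.

Doubling external vertices makes $\ICG_N(\bullet)$ cosimplicial. Let $T$ be the weight $g$ part of the total complex, graded by the total number of vertices. The theorem just quoted shows that $H^{g-1+n}(T)$ has dimension at most $n^{g+1}$, and vanishes for $n\leq 0$.

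Now fix the internal part of a graph, with $h$ legs. The cosimplicial differential acts on the span of the maps from the legs to $[n]$. This is the $h$-th tensor power of a cosimplicial vector space with cohomology $\K$ in degree one. Its cohomology is therefore spanned by the antisymmetrized bijection. Hence $T$ is quasi-isomorphic to its subcomplex of graphs with univalent, antisymmetrized external vertices. This subcomplex splits according to $h$, and the summand $h=1$ consists of the genus $g$ graphs with one hair.

Attaching a hair to a vertex in all ways is a chain map from $\GC_N$ to this summand. It has a left inverse: if the hair sits at a vertex with $m$ other half-edges, erase the hair and multiply by $(m-2)/(2g-2)$. This is a chain map because $m-2$ is additive under splittings. So $b_N(g,k)\leq\dim H^{g+2+k}(T)$, which is the claim.
\end{proof}

Let $\ve$ be small and $g$ large. By Proposition \ref{low} and part (i), we have $b_N(g,k)\leq(C\ve g)^g$ for all $k\notin[\ve g,(1-\ve)g]$, with $C$ independent of $\ve$. Choose $\ve$ with $C\ve<1/40$. There are fewer than $2g$ degrees, and $2\pi e<17.1$. So both assertions of (ii) follow from \eqref{euler}. \hfill$\square$

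\subsection{The proof of Theorem \ref{thmC}}\label{proofC}
We may take $\K=\mathbb C$. Write $\ham_{2n}=\prod_{k\geq1}S^kV$ with $\dim V=2n$ and $S^2V=\fsp_{2n}$. Continuous cochains are finite sums of homogeneous ones, and each weight $w\geq-2n$ is finite-dimensional. Put $h_w=\dim H(\ham_{2n})_w$. Counting cochains gives, for $0<\sigma\leq1$,
\begin{equation}\label{upper}
\sum_wh_we^{-\sigma w}\leq\prod_{k\geq1}\big(1+e^{-\sigma(k-2)}\big)^{\dim S^kV}\leq\exp(C\sigma^{-2n}).
\end{equation}
Taking $\sigma=W^{-1/(2n+1)}$ proves the upper bound of the theorem.

Let $\chi_w$ be the Euler characteristic of the relative cohomology $H(\ham_{2n},\fsp_{2n})_w$. The projection $\ham_{2n}\to\fsp_{2n}$ is a connection of weight zero. By Cartan's theorem (see \cite{GS}), there is thus a weight preserving spectral sequence
$$
S(\fsp_{2n}^*)^{\fsp_{2n}}\otimes H(\ham_{2n})\ \Longrightarrow\ H(\ham_{2n},\fsp_{2n}).
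$$
The first factor is a polynomial ring on $n$ generators of positive degree. Relative cochains of weight $w$ have degree at most $w+4n$. Hence
\begin{equation}\label{rel}
|\chi_w|\leq(w+4n+1)^nh_w .
\end{equation}

Let $u$ be the element of the maximal torus with eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_n}$ on $V$. The Weyl integration formula gives Perchik's formula: for $0<|t|<1$,
\begin{equation}\label{perchik}
\chi(t):=\sum_w\chi_wt^w=c_n\int_{[-\pi,\pi]^n}\det(1-t^{-1}u)\,e^{L(t,u)}\Delta(\theta)\,d\theta .
\end{equation}
Here $c_n>0$, the density is $\Delta=\prod_{\alpha>0}4\sin^2(\alpha(\theta)/2)$, and $e^L=\prod_{k\geq3}\det(1-t^{k-2}u\,|\,S^kV)$. Explicitly,
$$
L(t,u)=-\sum_{m\geq1}\frac{G(t^m,u^m)}m,\qquad G(t,u)=\sum_{k\geq3}t^{k-2}\,\mathrm{tr}(u\,|\,S^kV).
$$

\subsubsection{\bf Proposition}\label{saddle}
{\em Let $\phi=\pi/(2n+1)$, $\tau=se^{i\phi}$ and $t=e^{-\tau}$. As $s\to0^+$,}
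$$
\log|\chi(t)|\sim\zeta(2n+1)\cos\phi\cdot s^{-2n}.
$$

\begin{proof}
Write $\zeta=\zeta(2n+1)$. We have $\sum_{k\geq0}t^k\,\mathrm{tr}(u|S^kV)=\det(1-tu)^{-1}$. So for each fixed $m$, uniformly in real $\theta$,
\begin{equation}\label{G}
G(t^m,u^m)=t^{-m(n+2)}\prod_{j=1}^n\Big(4\sinh^2\frac{m\tau}2+4\sin^2\frac{m\theta_j}2\Big)^{-1}+O(1).
\end{equation}
Estimating the series for $G$ term by term gives, for all $m$,
\begin{equation}\label{dom}
|G(t^m,u^m)|\leq\frac{Cy}{(1-y)^{2n}}\leq C(ms)^{-2n},\qquad y=|t|^{m/2}.
\end{equation}
Both formulas also hold for complex $\theta$ with all $|\theta_j|\leq\frac16s\cos\phi$.

Put $\theta=s\eta$ and $f_s(\eta)=s^{2n}L(t,u)$. By \eqref{G}, \eqref{dom} and dominated convergence,
$$
f_s(\eta)\longrightarrow f(\eta)=-\zeta\prod_j(e^{2i\phi}+\eta_j^2)^{-1},
$$
uniformly on compact subsets of $\mathbb R^n$ and on a complex neighbourhood of $0$. Since $2n\phi=\pi-\phi$, we have
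$$
f(\eta)=\zeta e^{i\phi}-b\sum_j\eta_j^2+O(|\eta|^4),\qquad b=\zeta e^{-i\phi},\qquad \mathrm{Re}\,b>0 .
$$

\emph{The maximum of $\mathrm{Re}\,f$.} For real $\eta$, let $\beta_j\in(0,2\phi]$ be the argument of $e^{2i\phi}+\eta_j^2$. Then
$$
\mathrm{Re}\,f(\eta)=-\zeta\cos\Big(\sum_j\beta_j\Big)\prod_j\frac{\sin\beta_j}{\sin2\phi}.
$$
If $n\geq2$, then $2\phi<\pi/2$, so the product lies in $(0,1]$. Also $-\cos\sum\beta_j\leq\cos\phi$, with equality only at $\eta=0$. If $n=1$, the expression is a positive multiple of $-\sin2\beta_1$, whose only maximum on $(0,2\pi/3]$ is at the right endpoint. In both cases $\mathrm{Re}\,f$ has a strict global maximum $\zeta\cos\phi$ at $\eta=0$.

\emph{The region $|\eta|\geq R$.} Let $\kappa=\min_{y\geq0}|e^{2i\phi}+y|$. It equals $\sqrt3/2$ for $n=1$ and $1$ for $n\geq2$. By \eqref{G} and \eqref{dom}, the terms $m\geq2$ contribute at most $\kappa^{-n}(\zeta-1)+o(1)$ to $|f_s|$, uniformly in real $\theta$. For $\theta\in[-\pi,\pi]^n$ with $|\eta|\geq R$ and $R$ large, the term $m=1$ contributes at most $CR^{-2}+o(1)$. Now
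$$
\kappa^{-n}(\zeta-1)<0.24<0.6<\zeta\cos\phi\qquad\text{for all }n.
$$
Fix $R$ large. Combined with the previous paragraph, this shows that for each $\rho>0$ there is a $\gamma>0$ such that $\mathrm{Re}\,f_s\leq\zeta\cos\phi-\gamma$ on the whole part $|\eta|\geq\rho$ of the domain of integration, once $s$ is small. The other factors in \eqref{perchik} are bounded. So this part contributes $O(\exp((\zeta\cos\phi-\gamma)s^{-2n}))$.

\emph{The region $|\eta|\leq\rho$.} The function $f_s$ is invariant under permutations and sign changes of the $\eta_j$. By Cauchy's estimates,
$$
f_s(\eta)=f_s(0)-b_s\sum_j\eta_j^2+O(|\eta|^4)
$$
uniformly in $s$, with $b_s\to b$. Choose $\rho$ so small that $\mathrm{Re}(f_s(\eta)-f_s(0))\leq-\frac12\mathrm{Re}(b)|\eta|^2$ for real $|\eta|\leq\rho$ and small $s$.

Substitute $\eta=s^n\xi$. The function $s^{-2n}\det(1-t^{-1}u)$ is bounded on this region and tends to $e^{2in\phi}$ for fixed $\xi$. Put $\Delta_0=\prod_{\alpha>0}\alpha^2$, a non-negative homogeneous polynomial of degree $2n^2$. The function $s^{-2n^2(n+1)}\Delta(\theta)$ is at most $\Delta_0(\xi)$ and tends to it. By dominated convergence, the region contributes
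$$
c_n\,e^{2in\phi}\,s^{D}\exp\big(s^{-2n}f_s(0)\big)\Big(\int_{\mathbb R^n}e^{-b|\xi|^2}\Delta_0(\xi)\,d\xi+o(1)\Big),
$$
where $D$ depends only on $n$. The integral is a positive multiple of $b^{-n^2-n/2}$, so it is not zero. Since $\mathrm{Re}\,f_s(0)\to\zeta\cos\phi$, this contribution dominates the others, and the proposition follows.
\end{proof}

Put $\sigma=s\cos\phi$, so that $|t|=e^{-\sigma}$. By Proposition \ref{saddle} and \eqref{rel}, there is an $a>0$ such that for all small $\sigma$,
$$
\sum_w(w+4n+1)^nh_we^{-\sigma w}\geq\exp(a\sigma^{-2n}).
$$
By \eqref{upper}, applied with $\sigma/2$, the terms with $w>W$ sum to at most $C\sigma^{-n}e^{-\sigma W/4}\exp(C\sigma^{-2n})$. This is at most $1$ if $W=A\sigma^{-2n-1}$ with $A$ a large constant and $\sigma$ small. The remaining terms sum to at most $CW^n\sum_{w\leq W}h_w$. This proves the lower bound of the theorem for all large $W$.

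Finally, the cochains of bounded degree and weight at most $W$ form a space whose dimension is polynomial in $W$. So the cohomology is non-zero in infinitely many degrees. \hfill$\square$

\subsection{Some applications}\label{appl}
Equip $H(\GC_N)$ with the $L_\infty$-structure transferred from $\GC_N$. Its operations are additive in the genus.

\subsubsection{\bf Proposition}
{\em Fix $m\geq 3$, and let $X\subset H(\GC_N)$ be spanned by the classes, of all genera, with $k\leq m$ or $k\geq g-m$. Let $Y$ be the $L_\infty$-subalgebra generated by $X$. Then $(\dim Y_g/g!)^{1/g}\to0$. In particular, $Y_g$ is a vanishing fraction of the genus $g$ cohomology as $g\to\infty$ through even values.}

\begin{proof}
Let $\gamma>0$. By Theorem \ref{thmA}(i) and Proposition \ref{low}, there is an $A$ with $\dim X_h\leq A\gamma^hh!$ for all $h$. An iterated bracket of genus $g$ is specified by a planar tree with $l\leq g$ leaves, by genera $h_1+\dots+h_l=g$, and by inputs from the spaces $X_{h_i}$. There are at most $C^g$ choices for the tree and the genera. Since $\prod h_i!\leq g!/l!$ and $A^l/l!\leq e^A$, we get
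$$
\dim Y_g\leq e^A(C\gamma)^g\,g! .
$$
As $\gamma$ is arbitrary, the first claim follows. The second follows from \eqref{euler}.
\end{proof}

\begin{thebibliography}{FTW}
\bibitem[BN]{BN} D.~Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995).
\bibitem[BF]{BF} M.~Bestvina, M.~Feighn, \emph{The topology at infinity of $Out(F_n)$}, Invent. Math. 140 (2000).
\bibitem[Bj]{Bj} A.~Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in: Matroid Applications, Cambridge Univ. Press, 1992.
\bibitem[BR]{BR} B.~Bollob\'as, O.~Riordan, \emph{Linearized chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 9 (2000).
\bibitem[Bo]{Bo} M.~Borinsky, \emph{On the Euler characteristic of the commutative graph complex and the top-weight cohomology of the moduli space of curves}, arXiv:2405.04190.
\bibitem[CGP]{CGP} M.~Chan, S.~Galatius, S.~Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$}, J. Amer. Math. Soc. 34 (2021).
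\bibitem[CD]{CD} S.~Chmutov, S.~Duzhin, \emph{An upper bound for the number of Vassiliev knot invariants}, J. Knot Theory Ramifications 3 (1994).
\bibitem[Da]{Da} O.~Dasbach, \emph{On the combinatorial structure of primitive Vassiliev invariants III: a lower bound}, Commun. Contemp. Math. 2 (2000).
\bibitem[Fo]{Fo} J.~Folkman, \emph{The homology groups of a lattice}, J. Math. Mech. 15 (1966).
\bibitem[FTW]{FTW} B.~Fresse, V.~Turchin, T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem[Fu]{Fu} D.~B.~Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, 1986.
\bibitem[GKF]{GKF} I.~M.~Gelfand, D.~I.~Kalinin, D.~B.~Fuks, \emph{Cohomology of the Lie algebra of Hamiltonian formal vector fields}, Funct. Anal. Appl. 6 (1972).
\bibitem[GS]{GS} V.~Guillemin, S.~Sternberg, \emph{Supersymmetry and equivariant de Rham theory}, Springer, 1999.
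\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.
\bibitem[KM]{KM} D.~Kotschick, S.~Morita, \emph{The Gelfand--Kalinin--Fuks class and characteristic classes of transversely symplectic foliations}, arXiv:0910.3414.
\bibitem[MW]{MW} S.~Merkulov, T.~Willwacher, \emph{Deformation theory of Lie bialgebra properads}, arXiv preprint, 2015.
\bibitem[NW]{NW} F.~Naef, T.~Willwacher, \emph{An odd version of the Grothendieck--Teichm\"uller Lie algebra and the odd Deligne--Drinfeld conjecture}, arXiv:2610.41766.
\bibitem[Ng]{Ng} K.~Y.~Ng, \emph{Groups of ribbon knots}, Topology 37 (1998).
\bibitem[Op]{Op} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint, 2026.
\bibitem[Pe]{Pe} J.~Perchik, \emph{Cohomology of Hamiltonian and related formal vector field Lie algebras}, Topology 15 (1976).
\bibitem[SW]{SW} P.~\v Severa, T.~Willwacher, \emph{Equivalence of formalities of the little discs operad}, Duke Math. J. 160 (2011).
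\bibitem[St]{St} A.~Stoimenow, \emph{Enumeration of chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 7 (1998).
\bibitem[TW]{TW} V.~Turchin, T.~Willwacher, \emph{Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma}, Amer. J. Math. 140 (2018).
\bibitem[Wi1]{Wi1} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015).
\bibitem[Wi2]{Wi2} T.~Willwacher, \emph{The oriented graph complexes}, Comm. Math. Phys. 334 (2015).
\bibitem[Wi3]{Wi3} T.~Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.
\bibitem[Wr]{Wr} E.~M.~Wright, \emph{Asymptotic partition formulae I. Plane partitions}, Quart. J. Math. 2 (1931).
\bibitem[Za]{Za} D.~Zagier, \emph{Vassiliev invariants and a strange identity related to the Dedekind eta-function}, Topology 40 (2001).
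\end{thebibliography}

\end{document}
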